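\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Mon}{Mon}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Rational multisections of conic bundles]{On rational multisections of conic bundles and parametrizations by towers of Galois covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

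\begin{abstract}
We prove that a rational multisection of a very general conic bundle over $\PP^2$ with discriminant of degree $d>50$ has degree at least $2^{\lfloor d/6\rfloor-3}$, and that its monodromy group is never solvable. Both statements hold for all ruled multisections, and for these exponential growth is optimal. For $d\ge 228$ we deduce that the total space has no unirational parametrization, of any degree, that is composed of Galois covers. The same results hold for very general hypersurfaces of bidegree $(2,n)$ in $\PP^2\times\PP^2$, with $d=3n$. The proof lets the discriminant collapse onto a multiple of a smooth sextic. Iskovskikh's conjecture that these threefolds are not unirational remains open.
\end{abstract}

\maketitle

\section{Introduction, statement of the problem and background}\label{sIntro}

The ground field is $\CC$ unless another one is named. We consider conic bundles $X\to\PP^2$ of the following two kinds.
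\begin{itemize}
\item[(H)] $X\subset\PP^2\times\PP^2$ is a hypersurface $z^tAz=0$ of bidegree $(2,n)$, where $A$ is a very general symmetric $3\times3$ matrix of forms of degree $n$. The discriminant has degree $d=3n$.
\item[(P)] $X$ is a standard conic bundle whose discriminant $\Delta$ is a very general plane curve of degree $d$. The Prym structure, that is, the two-torsion line bundle $\eta\ne\sO_\Delta$ defined by the components of the singular fibers, is arbitrary.
\end{itemize}
``Very general'' means that the coefficients of $A$, or of an equation of $\Delta$, are algebraically independent over $\QQ$.

A \emph{multisection} is an irreducible surface $S\subset X$ dominating $\PP^2$. Its degree and its monodromy group are those of $S\to\PP^2$. By a criterion of Enriques, $X$ is unirational if and only if it has a rational multisection. Iskovskikh conjectured that there is none when $d$ is large; see \cite[\S14.2]{Pr18} and \cite{DJR26}. This would give the first rationally connected complex variety that is not unirational. We prove two theorems in this direction.

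\begin{theorem}\label{tMain}
Let $X$ be of kind \textup{(H)} or \textup{(P)} with $d>50$.
\begin{enumerate}
\item Every ruled multisection, in particular every rational one, has degree at least $2^{\lfloor d/6\rfloor-3}$. There is a ruled multisection of degree at most $2^d$.
\item The symmetric group $\fS_{\lfloor d/6\rfloor-2}$ is a subquotient of the monodromy group of every ruled multisection. In particular, no rational multisection is solvable by radicals over $\PP^2$.
\item Every multisection of degree less than $2^{\lfloor d/11\rfloor-3}$ is of general type.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{tTower}
Let $X$ be of kind \textup{(H)} or \textup{(P)} with $d\ge228$, and let
\[
\CC(X)=L_0\subset L_1\subset\dots\subset L_r
\]
be a tower in which every step is a finite Galois extension. Then $L_r$ is not purely transcendental over $\CC$.
\end{theorem}

Thus one cannot make $X$ rational by successively adjoining roots of functions.

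The weaker question of stable rationality has been settled by degeneration. B\"ohning and Graf von Bothmer \cite{BB18} showed that hypersurfaces of kind (H) are not stably rational for $n\ge2$, and Hassett, Kresch and Tschinkel \cite{HKT16} treated conic bundles with very general discriminant. The obstruction used there comes from the unirational examples of Artin and Mumford \cite{AM72}, so it says nothing about unirationality. Conic bundles with $d\le8$ are in fact unirational \cite{KM17}, and so are special ones of arbitrarily large degree \cite{MM21}.

On the negative side, Koll\'ar \cite{Ko17} excluded double sections with a branch curve of small degree. The result closest to ours is due to Diller, Ji and Riedl.

\begin{theorem}[{\cite[Thm.~1.1]{DJR26}}]
A conic bundle of kind \textup{(P)} with $d\ge18$ has no rational multisection of degree $2$.
\end{theorem}

Their proof uses the geometry of rational double planes and the algebraic hyperbolicity of $\PP^2\setminus\Delta$. They leave open whether $X$ has a unirational parametrization of degree two, which Theorem \ref{tTower} excludes for $d\ge228$. For certain Fano varieties, parametrizations by one abelian cover were excluded by Pukhlikov \cite{Pu20}.

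As in \cite{BB18}, we degenerate the discriminant, and we obtain the degeneration by pulling back a simpler conic bundle. Our limit, however, is highly nonreduced. There are two steps.
\begin{itemize}
\item[Step 1.] Let $k\approx d/6$ branches of the discriminant come together along a smooth sextic $\Gamma$. Rescaling the direction normal to $\Gamma$ gives a conic bundle over a line, defined over $\CC(\Gamma)$, with $k$ singular fibers. We arrange that it has no section over any extension of $\CC(\Gamma)$ of degree less than $2^{k-1}$.
\item[Step 2.] Show that in every degeneration of ruled covers of $\PP^2$, some sheet stays unramified along $\Gamma$. After rescaling, such a sheet is just an extension of the constant field $\CC(\Gamma)$, and Step 1 applies to it.
\end{itemize}
Step 2 refines Matsusaka's theorem that ruledness specializes, which underlies \cite{Ko95}. We prove it with limits of stable maps, a tool used by Chen, Church and Zhao \cite{CCZ24} to obtain multiplicative bounds for degrees of curves on complete intersections.

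The method cannot prove Iskovskikh's conjecture by itself: it treats rational and ruled multisections alike, and the latter exist. Note also that Theorem \ref{tMain} concerns the degree and monodromy of multisections, not those of maps $\PP^3\dashrightarrow X$.

It is convenient to work with fields. Let $x,y$ be affine coordinates on $\PP^2$, and let $K$ be algebraically closed of characteristic zero.

\begin{definition}\label{dFields}
A \emph{splitting field} of a smooth conic over a field $E$ is a finite extension $L$ over which it has a point. We write $\Mon(L/E)$ for the Galois group of the Galois closure. A finite extension $L$ of $K(x,y)$ has \emph{covering genus $\le\gamma$} if there is a $K$-embedding $L\subset\Omega(C)$, where $\Omega$ is an algebraically closed field of transcendence degree one over $K$ and $C$ is a smooth projective curve over $\Omega$ of genus at most $\gamma$.
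\end{definition}

Ruled surfaces have covering genus $0$. Surfaces that are not of general type have covering genus $\le2$. This follows from the Enriques classification, since K3 surfaces are covered by elliptic curves \cite[Ch.~13]{Hu16} and abelian surfaces are isogenous to principally polarized ones. We shall prove Theorem \ref{tMain} for all splitting fields of the generic fiber of $X$. These include the function fields of multisections.

Two standard facts about valuations will be used repeatedly.
\begin{itemize}
\item[(V1)] Let $L/E$ be a finite extension of valued fields, with residue fields $\lambda\supset\lambda_0$ of characteristic zero. Then $[\lambda:\lambda_0]\le[L:E]$, and $\Mon(\lambda/\lambda_0)$ is a quotient of a decomposition group in $\Mon(L/E)$.
\item[(V2)] On a smooth scheme over a valuation ring, the local ring at a generic point of the special fiber is a valuation ring.
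\end{itemize}
We also use two consequences of \cite[Thm.~1]{AM72}. A Brauer class of the function field of a smooth projective rational surface is determined by its residues along curves. If the residue along a smooth curve is branched at a point, then that point lies on a second curve with nonzero residue.

Section \ref{sDet} contains Step 1 and the case (H) of Theorem \ref{tMain}. Step 2 is stated there and proved in Section \ref{sStable}. The case (P) follows in Section \ref{sPrym}, and Theorem \ref{tTower} in Section \ref{sTower}.

\section{Determinantal conic bundles whose discriminant is close to a multiple curve}\label{sDet}

In this section $K=\bigcup_m\CC((\eps^{1/m}))$ is the field of Puiseux series, with valuation ring $\sO_K$. Let $F\in\CC[x,y]$ be the affine equation of a smooth projective plane curve $\Gamma$ of degree $e\ge6$. The equation
\[
F(x,y)=\eps t
\]
defines a smooth subscheme of $\Aff^3_{\sO_K}$. Its generic fiber is $\Aff^2_K$ and its special fiber is open in $\Gamma\times\Aff^1$. By (V2) it gives a valuation $v_\Gamma$ on $K(x,y)$ with residue field $\CC(\Gamma)(t)$. The precise form of Step 2 is as follows.

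\begin{theorem}\label{tSheet}
Let $L/K(x,y)$ be a finite extension of covering genus $\le\gamma$, and suppose $e\ge\max(6,4\gamma+3)$. Then $v_\Gamma$ has an extension to $L$ whose residue field is $\kappa'(t)$ for a finite extension $\kappa'$ of $\CC(\Gamma)$.
\end{theorem}

We first draw the consequences. Fix integers $h_1,h_2,h_3\ge1$ with sum $k$. Let $U$ be the affine space of symmetric $3\times3$ matrices $M(t)$ of polynomials such that
\[
M_{ii}\text{ is monic of degree }h_i,\qquad \deg M_{ij}<\tfrac12(h_i+h_j)\quad(i\ne j).
\]
Then $\det M$ is monic of degree $k$. At a simple root of $\det M$, the conic defined by $M$ is a pair of distinct lines. Hence, if $M$ is defined over a field and $\det M$ is separable, the absolute Galois group of that field acts on $k$ pairs of lines. It does so through a subgroup $G_M$ of the group of signed permutations
\[
B_k=\{\pm1\}^k\rtimes\fS_k .
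\]

\begin{lemma}\label{lGroup}
There is a parametrized line $M=M_0+xM_1$ in $U$ with the following properties. Viewed as a matrix over $\CC(\Gamma)[t]$, it has separable determinant, and $G_M$ contains all changes of an even number of signs. If all $h_i\ge2$, then $G_M$ also maps onto $\fS_k$.
\end{lemma}

\begin{proof}
Let $U^\circ\subset U$ be the open set where the determinant is separable, and let $G\subset B_k$ be the monodromy group of the lines over $U^\circ$. We first prove the assertions for $G$.

Take $M$ diagonal. The two lines over a root $w$ of $M_{11}$ correspond to the square roots of $-M_{22}(w)M_{33}(w)$, and likewise for the other entries. Move a root $w$ of one diagonal entry along a small loop around a root $w'$ of a different entry. This exchanges the two lines over $w$, exchanges the two lines over $w'$, and fixes all the others. The graph on the $k$ roots whose edges are these pairs is connected. So $G$ contains all even sign changes.

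Suppose all $h_i\ge2$. Exchanging two roots of $M_{11}$ gives a transposition in the image of $G$ in $\fS_k$. For $w\ne w'$, the affine linear map $M\mapsto(M(w),M(w'))$ from $U$ to pairs of symmetric matrices is surjective. The singular symmetric matrices form an irreducible variety. Hence the variety of triples $(M,w,w')$ with $w\ne w'$ and $\det M(w)=\det M(w')=0$ is irreducible. The image of $G$ is therefore $2$-transitive, and equals $\fS_k$.

By Bertini's theorem, a general line in $U$ still has monodromy group $G$. It defines a Galois extension $N/\CC(x)$ with group $G$. Translate the parameter on the line so that $N$ and $\CC(\Gamma)$ have no common branch point in $\Aff^1$. Then $N\cap\CC(\Gamma)$ is unramified over $\Aff^1$, so it equals $\CC(x)$. Thus $G_M=G$.
\end{proof}

Let $a_1,a_2,a_3$ be positive integers of the same parity. A symmetric $3\times3$ matrix of forms on $\PP^2$ has \emph{type} $(a_1,a_2,a_3)$ if its $(i,j)$ entry has degree $(a_i+a_j)/2$. We write its entries as polynomials in $x,y$.

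\begin{proposition}\label{pDet}
Let $e\ge\max(6,4\gamma+3)$. Suppose that $h_i=\lfloor a_i/e\rfloor\ge1$ for all $i$, and put $k=h_1+h_2+h_3$. Let $A$ be a very general matrix of type $(a_1,a_2,a_3)$, and let $L$ be a splitting field of the conic $z^tAz=0$ over $\CC(x,y)$, of covering genus $\le\gamma$. Then
\[
[L:\CC(x,y)]\ge2^{k-1}.
\]
If all $h_i\ge2$, then $\fS_k$ is a subquotient of $\Mon(L/\CC(x,y))$.
\end{proposition}

\begin{proof}
Take $M$ from Lemma \ref{lGroup}. The entries of $M_0(F/\eps)+xM_1(F/\eps)$ are polynomials over $K$ of degrees at most $(a_i+a_j)/2$. Add to each of their coefficients, including those that are zero, an element of the maximal ideal of $\sO_K$. This ideal is uncountable, so we can do it in such a way that the resulting symmetric matrix $A'$ has algebraically independent coefficients over $\QQ$. There is then a field isomorphism $\CC\simeq K$ taking $A$ to $A'$. We may therefore regard $L$ as a splitting field of $A'$ over $K(x,y)$.

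The matrix $A'$ is integral for $v_\Gamma$, and its reduction is $M$. Extend $v_\Gamma$ to $L$ as in Theorem \ref{tSheet}. Scaling an isotropic vector of $A'$ and reducing it, we get a nonzero isotropic vector $s$ of $M$ over $\kappa'(t)$. We may assume that its entries are coprime polynomials in $t$.

Let $w$ be a root of $\det M$. If $s(w)$ were in the kernel of $M(w)$, differentiating $s^tMs=0$ would give $s(w)^tM'(w)s(w)=0$. This would make $w$ a multiple root. So $s(w)$ lies on exactly one of the two lines over $w$.

We obtain a choice of one line from each of the $k$ pairs, and this choice is fixed by the absolute Galois group of $\kappa'$. Identify such choices with the vectors $(\pm1,\dots,\pm1)$. Every $G_M$-orbit contains an orbit of the even sign changes, which has $2^{k-1}$ elements. Hence $[\kappa':\CC(\Gamma)]\ge2^{k-1}$. Since $k\ge3$, the orbit spans $\QQ^k$, so $G_M$ acts faithfully on it. Hence $G_M$ is a quotient of $\Mon(\kappa'/\CC(\Gamma))$. Both assertions now follow from (V1).
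\end{proof}

The upper bound in Theorem \ref{tMain} comes from a classical construction, which is needed again in Section \ref{sTower}.

\begin{lemma}\label{lTsen}
Let $E$ be the function field of a complex curve. Suppose that the Brauer class of a conic over $E(u)$ has nonzero residue at no more than $m$ geometric points of $\PP^1_E$. Then the conic has a splitting field $E'(u)$ with $[E':E]\le2^m$ and with $\Mon(E'/E)$ a subquotient of $B_m$.
\end{lemma}

\begin{proof}
The residues define a double cover of a finite \'etale $E$-scheme of degree at most $m$. Let $E'$ be the field of definition of one of its at most $2^m$ geometric sections. Over $E'$ all residues vanish, so the class comes from $\mathrm{Br}(E')$. This group is zero by Tsen's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tMain} in case \textup{(H)}]
For any type with $a_1+a_2+a_3=d$ we have $k\ge\lfloor d/e\rfloor-2$. Apply Proposition \ref{pDet} to the type $(n,n,n)$, where $n\ge17$. The choice $(\gamma,e)=(0,6)$ gives (2) and the lower bound in (1). The choice $(\gamma,e)=(2,11)$ gives (3).

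In both cases (H) and (P), Lemma \ref{lTsen} applied to a general pencil of lines gives a ruled splitting field of degree at most $2^d$. Its image in $X$ is a ruled multisection.
\end{proof}

\section{Limits of covering families of curves via stable maps}\label{sStable}

We now prove Theorem \ref{tSheet}. Let $\kappa$ be an algebraically closed field of transcendence degree one over $\CC$. An irreducible curve over $\kappa$ with a morphism to $\PP^2_\kappa$ is called \emph{moving} if it dominates $\PP^2_\CC$. A moving curve is not contracted to a point of $\PP^2_\kappa$.

The first lemma is stated for a more general field $K$, for use in Section \ref{sPrym}.

\begin{lemma}\label{lLimit}
Let $K\supset\CC$ be algebraically closed, with a valuation that is trivial on $\CC$ and has residue field $\CC$. Let $K(x,y)\subset L\subset\Omega(C)$ be as in Definition \ref{dFields}. Then the valuation extends to $\Omega$, with valuation ring $R$ and residue field $\kappa$, in such a way that:
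\begin{enumerate}
\item $\kappa$ has transcendence degree one over $\CC$;
\item the morphism $C\to\PP^2_\Omega$ extends to a stable map $\Phi\colon\sC\to\PP^2_R$ whose special fiber $\sC_0$ has a moving component.
\end{enumerate}
Moreover, the Gauss valuation of $K(x,y)$ has an extension to $L$ whose residue field has covering genus $\le\gamma$.
\end{lemma}

\begin{proof}
The Gauss valuation has residue field $\CC(x,y)$. Extend it to a valuation $v$ of the algebraic extension $\Omega(C)$, and restrict $v$ to $\Omega$. In each of the steps $K\subset\Omega\subset\Omega(C)$ the transcendence degree of the residue field grows by at most one, and in total it grows by two. This gives (1).

The stack of stable maps to $\PP^2$ of given genus and degree is a proper Deligne--Mumford stack \cite{BM96}. As $\Omega$ is algebraically closed, $\Phi$ exists. The center of $v$ on $\sC$ lies in $\sC_0$ and maps to the generic point of $\PP^2_\CC$. By (1) it is not a closed point, so it is the generic point of a moving component $T$. By (V2) the residue field of $v$ is $\kappa(T)$. It contains the residue field of $v|_L$, and $T$ has geometric genus at most $\gamma$.
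\end{proof}

Call a point of $\Gamma(\kappa)$ \emph{variable} if it is not in $\Gamma(\CC)$. Let $T$ be a smooth projective curve over $\kappa$ and $\psi\colon T\to\PP^2_\kappa$ a moving map. A point $z\in T$ is \emph{good} if $\psi(z)$ is a variable point of $\Gamma$ and $\psi^*\Gamma$ has multiplicity one at $z$. Good points are counted by the usual ramification argument for covering families.

\begin{lemma}\label{lGood}
If $T$ has genus $g$ and $\psi^*\sO(1)$ has degree $m$, the number $s$ of good points satisfies
\[
s\ge(e-6)m+4-4g .
\]
\end{lemma}

\begin{proof}
Spread $T$ out to a smooth family over a complex curve, such that the points of $\psi^{-1}(\Gamma)$ become sections. Then $\psi$ is a dominant morphism from a smooth surface to $\PP^2$. Its ramification divisor has degree $2g-2+3m$ on a general fiber.

Consider a section along which $\psi^*\Gamma$ has multiplicity $\mu$, and let $z$ be a local equation for it. The pullback of a local equation $f$ of $\Gamma$ is $z^\mu$ times a unit. So the ramification divisor has multiplicity at least $\mu-1$ along the section. Suppose that the section is contracted to a point of $\Gamma(\CC)$, and complete $f$ to local coordinates $f,f_1$ there. The pullback of $f_1$ is divisible by $z$, so that of $df\wedge df_1$ is divisible by $z^\mu$.

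Thus the ramification multiplicity is at least $\mu/2$ at every point that is not good. Summing gives $2g-2+3m\ge(em-s)/2$.
\end{proof}

A good point on the normalization of a component of $\sC_0$ may lie over a node. If this always happens, the genus of $\sC_0$ is too large.

\begin{proposition}\label{pSmooth}
Let $\sC_0\to\PP^2_\kappa$ be a stable map of arithmetic genus at most $\gamma$, without marked points, which has a moving component. If $e\ge\max(6,4\gamma+3)$, then some smooth point of $\sC_0$ is a good point of a moving component.
\end{proposition}

\begin{proof}
Consider the union of the moving components and of the components contracted to variable points of $\Gamma$. Let $Z$ be a connected component of this union that contains a moving curve.

Every component of $\sC_0$ whose image contains a variable point of $\Gamma$ belongs to the union. Indeed, the closure of its image in $\PP^2_\CC$ contains $\Gamma$. So it is either moving or maps to $\Gamma_\kappa$. In the second case it is contracted, because $\Gamma$ has genus $(e-1)(e-2)/2>\gamma$. Consequently, a node of $\sC_0$ that lies on $Z$ and maps to a variable point of $\Gamma$ is a node of $Z$.

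Suppose the proposition is false. For a component $T$ of $Z$, let $g_T$ be its geometric genus and $n_T$ the number of points of its normalization lying over nodes of $Z$. If $T$ is contracted, all nodes of $\sC_0$ on $T$ are counted, so $2g_T-2+n_T>0$ by stability. If $T$ is moving, all its $s_T$ good points are counted, and Lemma \ref{lGood} gives
\[
2g_T-2+n_T\ \ge\ 2g_T-2+\frac{s_T}2\ \ge\ \frac{e-6}2\ \ge\ 0 .
\]
Therefore
\[
2\gamma-2\ \ge\ 2p_a(Z)-2\ =\ \sum_T(2g_T-2+n_T)\ \ge\ \frac{e-6}2 .
\]
This contradicts $e\ge4\gamma+3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tSheet}]
Take $\Phi\colon\sC\to\PP^2_R$ from Lemma \ref{lLimit} and a point $z\in\sC_0$ from Proposition \ref{pSmooth}. The point $\Phi(z)$ is variable. Hence it lies in the affine plane, and it identifies $\kappa$ with an algebraic closure of $\CC(\Gamma)$.

The curve $\sC$ is smooth over $R$ at $z$, and $\Phi^*F$ restricts to a local parameter of $\sC_0$ there. So $\Phi^*F$ defines an \'etale morphism from a neighborhood of $z$ to $\Aff^1_R$. Pull it back along
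\[
\Aff^1_R\to\Aff^1_R,\qquad t\mapsto\eps t .
\]
The result is a smooth $R$-scheme on which $\Phi^*F=\eps t$. Its generic fiber is open in $C$, and $\{z\}\times\Aff^1_\kappa$ is a component of its special fiber. By (V2) this component defines a valuation $v$ of $\Omega(C)$ with residue field $\kappa(t)$.

The functions $x,y,t$ are integral for $v$, and their residues define the generic point of $\Gamma\times\Aff^1$. Hence $v$ extends $v_\Gamma$. The residue field of $v|_L$ is a finite subextension of $\kappa(t)/\CC(\Gamma)(t)$. This extension is Galois with group $\Gal(\kappa/\CC(\Gamma))$, so the subextension has the form $\kappa'(t)$.
\end{proof}

\section{A theorem of Beauville and the case of a very general Prym curve}\label{sPrym}

For large $d$, the discriminants in Proposition \ref{pDet} are special plane curves. To pass to case (P) we need to know the components of the space of plane Prym curves. For odd $d$, the \emph{parity} of $(\Delta,\eta)$ is that of $h^0(\theta)$, where $\theta=\eta((d-3)/2)$ is the associated theta characteristic. It is constant in families.

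\begin{theorem}[Beauville]\label{tBeau}
The monodromy group of the family of smooth plane curves of degree $d\ge4$ acts transitively on the nontrivial two-torsion line bundles if $d$ is even. If $d$ is odd, it acts transitively on those of a given parity.
\end{theorem}

Indeed, by \cite[Th\'eor\`eme 4]{Be86} the monodromy group is the symplectic group for even $d$, and the stabilizer of the quadratic form attached to $\sO((d-3)/2)$ for odd $d$. Transitivity follows from Witt's theorem.

\begin{lemma}\label{lTypes}
Let $d>50$. There is a type $(a_1,a_2,a_3)$ with sum $d$ and all $a_i\ge12$ for which the conic bundle of a very general matrix has smooth discriminant $\Delta_0$ and nontrivial Prym structure $\eta_0$. For odd $d$, both parities occur.
\end{lemma}

\begin{proof}
Symmetric matrices of corank two have codimension three, so $\Delta_0$ is smooth by Bertini's theorem. By Proposition \ref{pDet} the generic conic has no rational point, so $\eta_0$ is nontrivial. For even $d$ take the type $(18,20,d-38)$.

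For odd $d$ the matrix defines a theta characteristic $\theta$, see \cite[\S4]{Be00}:
\[
0\to\bigoplus_i\sO_{\PP^2}\Bigl(-\frac{a_i+3}2\Bigr)\xrightarrow{\ A\ }\bigoplus_i\sO_{\PP^2}\Bigl(\frac{a_i-3}2\Bigr)\to\theta\to0 .
\]
The double cover of $\Delta_0$ is given by the square root of a principal $2\times2$ minor. That minor cuts out twice the zero divisor of the corresponding generator of $\theta$. Hence $\theta=\eta_0((d-3)/2)$. The resolution gives $h^0(\theta)=\sum_i(a_i^2-1)/8$. For the types $(19,19,d-38)$ and $(13,25,d-38)$ these numbers differ by $9$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tMain} in case \textup{(P)}]
Choose $(\Delta_0,\eta_0)$ by Lemma \ref{lTypes}, with the parity of $(\Delta,\eta)$ if $d$ is odd. Let $\alpha_0$ be the Brauer class of its generic conic. After a base change of the pencil spanned by $\Delta_0$ and $\Delta$, we get a family of smooth Prym curves $\mathcal D\subset\PP^2\times T$ over a smooth curve $T$, with fiber $(\Delta_0,\eta_0)$ over a point $o$. Let $K$ be an algebraic closure of $\CC(T)$, with an extension of the valuation at $o$.

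The generic member of the pencil specializes to $\Delta$, so its coefficients are algebraically independent over $\QQ$. By Theorem \ref{tBeau}, some isomorphism $\CC\simeq K$ takes $(\Delta,\eta)$ to the geometric generic fiber of $\mathcal D$. It takes the generic fiber of $X$ to a conic over $K(x,y)$, with Brauer class $\alpha$. Replacing $T$ by a cover, we may assume that this conic is defined over $\CC(T)(x,y)$. We may also assume that $\mathcal D$ is the only horizontal ramification divisor of $\alpha$, with residue the given \'etale double cover. After one more base change, ramified to order two at $o$, the class $\alpha$ is unramified along $\PP^2\times\{o\}$. The conic then has smooth reduction there.

We claim that this reduction has class $\alpha_0$. Let $\sO$ be the local ring of $\PP^2\times T$ at the generic point of a curve in $\PP^2\times\{o\}$. It is regular of dimension two, so a Brauer class without residues at its primes of height one lies in $\mathrm{Br}(\sO)$ \cite[Prop.~7.4]{AG60}. If the curve is not $\Delta_0$, then $\alpha\in\mathrm{Br}(\sO)$, and the reduction has no residue along it. If the curve is $\Delta_0$, let $f\in\sO$ be an equation of $\mathcal D$, and let $c\in\sO^\times$ define the double cover modulo $f$. Then $\alpha-(c,f)\in\mathrm{Br}(\sO)$, so the reduction has residue $\eta_0$. This proves the claim.

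Now let $L/K(x,y)$ be a splitting field of covering genus $\le\gamma$. By Lemma \ref{lLimit}, the Gauss valuation has an extension to $L$ whose residue field $\lambda$ has covering genus $\le\gamma$. Reducing an $L$-point of the conic shows that $\lambda$ splits $\alpha_0$. Apply Proposition \ref{pDet} to $\lambda$, with $(\gamma,e)=(0,6)$ or $(2,11)$ as in case (H). By (V1) its conclusions pass to $L$.
\end{proof}

\section{Galois covers of conics and the proof of Theorem \ref{tTower}}\label{sTower}

We shall show that a unirational threefold reached from $X$ by Galois covers is always birational to a pullback of $X$ to a cover of the base. The first lemma is a variant for Galois covers of the inequality behind Sarkisov's rigidity theorem \cite{Sa82}. The \emph{ramification divisor} of a conic over the function field of a smooth surface is the sum of the curves along which its Brauer class has nonzero residue.

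\begin{lemma}\label{lCanonical}
Let $S$ be a smooth projective surface with function field $E$. Let $Q$ be a smooth conic over $E$ whose ramification divisor $D$ has simple normal crossings. Let $L/E(Q)$ be a finite Galois extension, branched at $b\ge4$ geometric points of $Q$. If $Y$ is a smooth projective model of $L$ with a morphism $f\colon Y\to S$, then
\[
K_Y-f^*\bigl(K_S+\tfrac1{12}D\bigr)
\]
is $\QQ$-linearly equivalent to an effective divisor.
\end{lemma}

\begin{proof}
Let $P_1,\dots,P_b\in Q(\bar E)$ be the branch points. For $i\ne j$ choose $h_{ij}\in\bar E(Q)$ with divisor $P_i-P_j$. Fix a rational $2$-form $\sigma\ne0$ on $S$, and put
\[
N=b(b-1),\qquad \Theta=\prod_{i\ne j}\bigl(\dlog h_{ij}\wedge\sigma\bigr).
\]
Multiplying $h_{ij}$ by an element of $\bar E^\times$ does not change its factor. So $\Theta$ is Galois invariant and defines a rational $N$-canonical form on $Y$. We show that
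\begin{equation}\label{fDiv}
\tfrac1N\dv\Theta\ \ge\ f^*\bigl(\dv\sigma+\tfrac1{12}D\bigr).
\end{equation}
Let $v$ be the normalized valuation of a prime divisor of $Y$.

Suppose first that $v$ is trivial on $E$. Then $\Theta$ can have a pole only if $v$ lies over some $P_i$. The cover is Galois, so it is ramified at $v$. The $2(b-1)$ factors involving $i$ have simple poles, and all the other factors vanish. So $\Theta$ has order at least $(b-1)(b-4)\ge0$.

Otherwise $v|_E=rv_0$, where $r\ge1$ and $v_0$ is a normalized divisorial valuation of $E$. Let $a\ge1$ be its log discrepancy over $S$. Then $a=1$ exactly when $v_0$ belongs to a curve on $S$, and $v_0(D)\le a$ because $D$ has normal crossings. Choose a uniformizer $\pi$ of $v_0$ and a unit $u$ with transcendental residue. Then
\[
\sigma=g\,\dlog\pi\wedge\dlog u,\qquad v_0(g)=v_0(\dv\sigma)+a .
\]
Extend $v$ to an algebraic closure of $L$, and measure the order of a $3$-form against a generator of the logarithmic $3$-forms. This order is unchanged by finite extensions, and on $L$ it is the usual order plus one. It is nonnegative on every wedge product of three logarithmic differentials. Since $\dlog h=\frac{h-1}h\dlog(h-1)$, the coefficient of our divisor in $\frac1N\dv\Theta$ is at least
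\[
r\,v_0(g)-1+\delta,\qquad\text{where }\ \delta=\frac1N\sum_{i\ne j}\max\bigl(0,v(h_{ij}-1)\bigr).
\]
It therefore suffices to choose the $h_{ij}$ such that
\[
r\bigl(a-\tfrac1{12}v_0(D)\bigr)+\delta\ \ge\ 1 .
\]
This is automatic if $v_0(D)=0$ or $ra\ge2$. In the remaining case $r=1$, the valuation $v_0$ belongs to a component of $D$, and we need $\delta\ge\frac1{12}$.

In that case, for a suitable uniformizer $\pi$, the conic has an equation $z_1^2-cz_2^2=\pi z_3^2$, where $c$ is a unit whose residue is not a square. The functions
\[
\xi=\frac{z_1+\sqrt c\,z_2}{z_3},\qquad \xi'=\frac{z_1-\sqrt c\,z_2}{z_3}
\]
are coordinates on $Q_{\bar E}$, and $\xi\xi'=\pi$. Their values under $v$ are integers, because $L(\sqrt c)/L$ is unramified at $v$. These values add up to $1$, so we may assume $v(\xi)\le0$.

Since $v_0$ is inert in $E(\sqrt c)$, some $\tau\in\Gal(\bar E/E)$ preserves $v|_{\bar E}$ and changes the sign of $\sqrt c$. It permutes the $P_i$, and
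\[
v\bigl(\xi(\tau P_i)\bigr)=1-v\bigl(\xi(P_i)\bigr),
\]
where the values $\pm\infty$ are allowed. So at least $b/2$ of the points satisfy $v(\xi(P_i))\ge\frac12$. For two such points take
\[
h_{ij}=\frac{\xi-\xi(P_i)}{\xi-\xi(P_j)} .
\]
Then $v(h_{ij}-1)\ge\frac12$, and hence
\[
\delta\ \ge\ \frac12\cdot\frac{(b/2)(b/2-1)}{b(b-1)}\ =\ \frac{b-2}{8(b-1)}\ \ge\ \frac1{12}.
\]
This proves \eqref{fDiv}.
\end{proof}

To use the lemma along a tower, we must control $K_S+\frac1{12}D$ on rational covers $S$ of $\PP^2$ of unbounded degree. Theorem \ref{tMain}(2) does this. Call a finite group \emph{small} if the alternating group $\fA_{36}$ is not one of its subquotients. As $\fA_{36}$ is simple, small groups are closed under subgroups, quotients and extensions. The monodromy group of a tower embeds in the wreath product of the monodromy groups of its steps. So it is small if these are.

\begin{proposition}\label{pPseff}
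Let $X$ be as in Theorem \ref{tTower}, with generic fiber $Q$. Let $E/\CC(x,y)$ be a finite extension with small monodromy group, and suppose that $E$ is a rational function field. Let $S$ be a smooth projective model of $E$ on which the ramification divisor $D$ of $Q_E$ has simple normal crossings. Then $Q(E)=\emptyset$, and $K_S+\frac1{12}D$ is pseudoeffective.
\end{proposition}

\begin{proof}
We have $\lfloor d/6\rfloor-2\ge36$. By Theorem \ref{tMain}(2), as proved for splitting fields, no ruled splitting field of $Q$ has small monodromy group. In particular $Q(E)=\emptyset$.

Suppose that $K_S+\frac1{12}D$ is not pseudoeffective, and run the minimal model program for the klt pair $(S,\frac1{12}D)$. Every component $C$ of $D$ satisfies
\[
(K_S+D)\cdot C=2p_a(C)-2+(D-C)\cdot C\ge0 .
\]
Indeed, if $C\simeq\PP^1$, its residue is branched in at least two points, and these lie on other components of $D$. So an irreducible curve with $D\cdot C<0$ has $(K_S+\frac1{12}D)\cdot C>0$. It follows that every negative extremal ray of the pair is $K_S$-negative.

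Each birational step thus contracts a $(-1)$-curve. The image of $D$ is again the ramification divisor, so the argument can be repeated. The program ends with $\PP^2$ and $\deg D<36$, or with a $\PP^1$-bundle on whose fibers $D$ has degree less than $24$. In both cases Lemma \ref{lTsen} applies with $m=35$. The group $B_{35}$ is small. We obtain a ruled splitting field with small monodromy group over $E$, hence over $\CC(x,y)$. This is a contradiction.
\end{proof}

Finite groups of automorphisms of $\CC(x,y)$ over $\CC$ are small. Such a group acts biregularly on a del Pezzo surface or on a conic bundle \cite[\S3]{DI09}. It is therefore built by extensions from subgroups of the Weyl group of $E_8$ and finite subgroups of $\mathrm{PGL}_2$ and $\mathrm{PGL}_3$ in characteristic zero, and all of these are small.

\begin{proof}[Proof of Theorem \ref{tTower}]
Suppose $L_r=\CC(\PP^3)$. Choose homogeneous coordinates $u_0,\dots,u_3$ such that each coordinate plane dominates the base $\PP^2$ of $X$. Extend the tower by the Galois step
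\[
L_{r+1}=\CC\bigl(\sqrt{u_1/u_0},\sqrt{u_2/u_0},\sqrt{u_3/u_0}\bigr).
\]
All the fields $L_j$ are unirational. Let $E_j$ be the algebraic closure of $E_0=\CC(x,y)$ in $L_j$. By Castelnuovo's theorem $E_j$ is a rational function field. The group $\Gal(L_j/L_{j-1})$ preserves $E_j$, with fixed field $E_j\cap L_{j-1}=E_{j-1}$. So $E_j/E_{j-1}$ is Galois with small group, and Proposition \ref{pPseff} applies to every $E_j$.

We show by induction that $L_j\simeq E_j(Q)$ over $E_j$. This is clear for $j=0$. If it holds for $j-1$, then $L_j$ is a Galois extension of $E_jL_{j-1}\simeq E_j(Q)$. Let $b_j$ be the number of its geometric branch points on the conic. This number is even, because $Q(E_j)=\emptyset$. If $b_j\ge4$, then Lemma \ref{lCanonical} and Proposition \ref{pPseff} show that a smooth projective model of $L_j$ has pseudoeffective canonical class. That is impossible for a unirational threefold. Hence $b_j\le2$.

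By the Hurwitz formula, $L_j$ is then the function field of a conic $Q'$ over $E_j$. It dominates $Q_{E_j}$, so it splits the nonzero Brauer class of $Q_{E_j}$. By Witt's theorem, the only nonzero class that $E_j(Q')$ can split is that of $Q'$. Therefore $Q'\simeq Q_{E_j}$, which completes the induction.

In particular $b_{r+1}\le2$. But the four coordinate planes define four distinct closed points of the conic $Q_{E_r}$, and $L_{r+1}$ is ramified over each of them. So $b_{r+1}\ge4$, a contradiction.
\end{proof}

\end{document}
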